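# Mean-field behaviour on transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that percolation obeys the triangle condition on every sufficiently spread-out version of a transitive graph whose volume growth has dimension greater than 6. For unimodular graphs, we prove the corresponding results for lattice trees above dimension 8, and for the self-avoiding walk and the Ising model above dimension 4. The results apply to all finitely generated groups with this growth, amenable or not. The proof compares the two-point function, as an operator, with that of simple random walk, which up to normalisation is also that of the mean-field lattice trees of Borgs, Chayes, van der Hofstad and Slade. It uses neither the Fourier transform nor the lace expansion.

## 1 Introduction

Above an upper critical dimension $d_c$, a lattice model is expected to have the critical exponents of its mean-field counterpart. The predicted value of $d_c$ is 4 for the self-avoiding walk and the Ising model, 6 for percolation, and 8 for lattice trees. On $\mathbb Z^d$, mean-field behaviour has been proved for all $d>d_c$, provided that the model is sufficiently *spread out* or has some other small parameter [6, 11, 12, 24]. The main step is to bound a diagram built from the critical two-point function: the bubble, the triangle or the square.

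It is widely believed that the abelian structure of $\mathbb Z^d$ is irrelevant, and that the same behaviour occurs on every transitive graph whose balls grow faster than $r^{d_c}$. For percolation, this is known for several classes of nonamenable graphs, including highly nonamenable graphs [25], nonamenable graphs of large girth [20], hyperbolic graphs [14] and nonunimodular graphs [15]. See [13, 20] for the self-avoiding walk. These proofs rely on nonamenability, whereas the proofs for $\mathbb Z^d$ rely on Fourier analysis or on Euclidean random walk estimates. To our knowledge, even the spread-out problem has remained open for the Heisenberg groups and for amenable groups of superpolynomial growth. For spread-out percolation on transitive graphs of polynomial growth, the leading asymptotics of the critical point were found in [26].

In this paper, we solve the spread-out problem for all four models, on all unimodular transitive graphs, in all dimensions above $d_c$. More generally, we show that mean-field behaviour follows from large degree together with a bound on the return probabilities of simple random walk.

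For lattice trees, we parametrise the two-point function as in the mean-field model of Borgs, Chayes, van der Hofstad and Slade [4], which consists of embedded Poisson branching trees. They show that lattice trees are the self-avoiding configurations of this model. They also give the backbone its own activity $\zeta$, and identify the two-point function as that of a random walk carrying a one-point function at each site. Both observations make sense on any regular graph. When only $\zeta$ varies, the one-point function is constant, and the mean-field two-point function solves an operator Riccati equation. We show that the interacting two-point function is trapped, in the order of quadratic forms, between two small perturbations of this solution.

The closest earlier work is that of Duminil-Copin, Markar, Panis and Slade [7]. They derive mean-field behaviour for these models on $\mathbb Z^d$ from a pair of classical inequalities, by following the susceptibility and the second moment of the two-point function. We take from [7] the idea that such a pair suffices. We replace the second moment by the whole Dirichlet form, and Euclidean estimates by a trace. Comparison of Dirichlet forms by means of a trace is a known tool for random walks on groups [23].

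Our method needs large degree, so it does not settle the conjecture for an arbitrary transitive graph that has not been spread out. We also make no claim about scaling limits.

## 2 Results

Let $\mathbb G$ be an infinite connected simple graph, with vertex set $V$, finite degree $\Delta$, and a distinguished vertex $o$. Let $\Gamma$ be a transitive group of automorphisms. A *kernel* is a function $K:V\times V\to\mathbb R$ with $K(\gamma x,\gamma y)=K(x,y)$ for all $\gamma\in\Gamma$. Unless stated otherwise, we assume *unimodularity*: $\sum_yK(o,y)=\sum_yK(y,o)$ for every nonnegative kernel. This holds for Cayley graphs and for amenable transitive graphs [19, Chapter 8].

Kernels are multiplied as matrices, and $K\circ K'$ denotes the entrywise product. We write

$$\|K\|_1=\sum_y|K(o,y)|,\qquad \|K\|_\infty=\sup_y|K(o,y)|,\qquad \operatorname{tr}K=K(o,o).$$

Let $D$ be the transition matrix of simple random walk on $\mathbb G$. Our hypothesis is that, for real numbers $d$ and $\kappa$,

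$$\operatorname{tr}\Big[\Big(\frac{I+D}{2}\Big)^n\Big]\le\kappa n^{-d/2}\qquad(n\ge1).\tag{2.1}$$

For three of the models, the two-point function $G_t(x,y)$ is defined as follows.

- For *percolation*, it is the probability that $x$ is connected to $y$, when bonds are independently open with probability $p=t/\Delta$.
- For the *self-avoiding walk*, it is the sum of $(t/\Delta)^{|\omega|}$ over self-avoiding walks $\omega$ from $x$ to $y$.
- For the *Ising model*, it is $\langle\sigma_x\sigma_y\rangle$ in the free state, with coupling $t/\Delta$ on each bond.

Let $\chi_t=\|G_t\|_1$ and $t_c=\sup\{t:\chi_t<\infty\}$. For percolation and the Ising model, this is the usual critical point [8]. In each case $G_t$ increases to $G_{t_c}$ as $t\uparrow t_c$.

**Theorem 2.1** *Let $d>6$, $\kappa<\infty$ and $\eta>0$. There is a $\Delta_0(d,\kappa,\eta)$ such that, if (2.1) holds and $\Delta\ge\Delta_0$, then percolation on $\mathbb G$ obeys $\operatorname{tr}G_{t_c}^3\le1+\eta$ and*

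$$1\le(t_c-t)\chi_t\le1+\eta\qquad(0\le t<t_c).\tag{2.2}$$

The bound $\operatorname{tr}G_{t_c}^3<\infty$ is the triangle condition of [2]. On a unimodular transitive graph, it is known to imply that the cluster $\mathcal C$ of $o$ obeys

$$\mathbb P_{p_c}(|\mathcal C|\ge n)\asymp n^{-1/2},\qquad \mathbb P_p(|\mathcal C|=\infty)\asymp p-p_c\quad(p\downarrow p_c),$$

where $\asymp$ denotes equality up to bounded positive factors [3, 16, 25]. The case $t=0$ of (2.2) gives $1\le\Delta p_c\le1+\eta$.

**Theorem 2.2** *Let $d>4$, $\kappa<\infty$ and $\eta>0$. There is a $\Delta_0(d,\kappa,\eta)$ such that, if (2.1) holds and $\Delta\ge\Delta_0$, then the self-avoiding walk and the Ising model on $\mathbb G$ obey $\operatorname{tr}G_{t_c}^2\le1+\eta$ and (2.2).*

A *lattice tree* is a finite subtree $A$ of $\mathbb G$, possibly a single vertex. We write $|A|$ for its number of vertices and $d_A$ for its graph distance, and give it the weight $w(A)=(z/\Delta)^{|A|-1}$. The one-point and two-point functions are

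$$g(z)=\sum_{A\ni o}w(A),\qquad \tau_{z,\zeta}(x,y)=\sum_{A\ni x,y}w(A)\,\zeta^{d_A(x,y)}\quad(0\le\zeta\le1).$$

Let $z_c$ be the radius of convergence of $g$. Let $\tau_z=\tau_{z,1}$, and let $X(z)=\|\tau_z\|_1$ be the susceptibility. In this normalisation, the mean-field model of [4, Theorems 2.1 and 2.2] has

$$g=e^{zg},\qquad \tau_{z,\zeta}=g\,(I-\zeta zg\,D)^{-1},\tag{2.3}$$

with critical values $z=e^{-1}$ and $g=e$.

**Theorem 2.3** *Let $d>8$, $\kappa<\infty$ and $\eta>0$. There is a $\Delta_0(d,\kappa,\eta)$ such that, if (2.1) holds and $\Delta\ge\Delta_0$, then lattice trees on $\mathbb G$ obey*

$$|z_c-e^{-1}|\le\eta,\qquad|g(z_c)-e|\le\eta,\qquad \operatorname{tr}\tau_{z_c}^4\le(1+\eta)g(z_c)^4,$$

*and $X(z)\asymp(z_c-z)^{-1/2}$ for $0\le z<z_c$, with absolute constants.*

For spread-out models on $\mathbb Z^d$, the limiting critical values 1 and $e^{-1}$ are due to Penrose [21, 22].

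We now turn to spread-out graphs. Let $B(x,r)$ be the ball of radius $r$ about $x$ in $\mathbb G$. The graph $\mathbb G_R$ has vertex set $V$, with distinct vertices adjacent when their distance in $\mathbb G$ is at most $R$.

**Theorem 2.4** *Suppose that $|B(o,r)|\ge cr^d$ for some $c>0$ and all $r\ge1$. Then $\mathbb G_R$ obeys (2.1) with $\kappa$ independent of $R$. Consequently, for all large $R$, the conclusions of Theorems 2.1, 2.2 and 2.3 hold on $\mathbb G_R$ when $d>6$, $d>4$ and $d>8$, respectively.*

For percolation, the unimodularity assumption can be removed from the triangle condition. Indeed, it is proved in [15] that the triangle condition holds on every graph with a closed transitive nonunimodular group of automorphisms. Thus *every transitive graph with at least 7-dimensional growth obeys the triangle condition, once it is sufficiently spread out*.

If $\mathbb G$ is a Cayley graph, then so is $\mathbb G_R$. Every finitely generated group of superpolynomial growth therefore has a Cayley graph on which all four models are mean-field. Examples are the lamplighter groups and the Grigorchuk group. The same holds for nilpotent groups of growth degree at least 9.

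The proofs are arranged as follows. Section 3 derives the differential inequalities that the four models share. Section 4 contains the comparison with the mean-field model, which is the main step. Theorems 2.1–2.3 are proved in Section 5, and Theorem 2.4 in Section 6.

## 3 The two-point functions

After division by $g$, the mean-field two-point function in (2.3) is $(I-tD)^{-1}$ with $t=\zeta zg$. It solves $G'=GDG$. In this section, we show that each interacting model obeys this equation up to a diagrammatic error. The arguments are standard [1, 2, 5, 27]. Inequalities $\le$ between kernels are entrywise.

Let $a\in\{0,1,2\}$ and $b>0$. We call a family $(G_t)_{0\le t\le s}$ of symmetric nonnegative kernels *admissible of type $(a,b)$* if it is nondecreasing in $t$, is continuously differentiable in the norm $\|\cdot\|_1$, has $G_0=I$, and obeys

$$G_tDG_t-G_tH_tG_t\le G_t'\le G_tDG_t,\qquad H_t=b\,G_s^a\circ(G_tDG_t).\tag{3.1}$$

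With $\chi_t=\|G_t\|_1$, summation of (3.1) gives

$$(1-\|H_s\|_1)\chi_t^2\le\chi_t'\le\chi_t^2.\tag{3.2}$$

**Lemma 3.1** *For $s<t_c$, the percolation two-point function is admissible of type $(1,1)$, and those of the self-avoiding walk and the Ising model are admissible of type $(0,1)$. For lattice trees with $0<z<z_c$ fixed, the family*

$$G_t=\tau_{z,\zeta}/g(z),\qquad t=\zeta zg(z),\qquad s=zg(z)$$

*is admissible of type $(2,g(z)^4)$.*

**Proof.** We begin with lattice trees. Differentiability follows from the power series. Differentiation in $\zeta$ marks a bond $(u,v)$ on the backbone from $x$ to $y$. Removing this bond gives

$$\partial_\zeta\tau_{z,\zeta}(x,y)=z\sum_{u,v}D(u,v)\sum_{A_1\ni x,u}\;\sum_{A_2\ni v,y}w(A_1)w(A_2)\,\zeta^{d_{A_1}(x,u)+d_{A_2}(v,y)}\,\mathbf 1[A_1\cap A_2=\varnothing].$$

Omitting the indicator gives the upper bound in (3.1). For the lower bound, we subtract the terms in which both trees contain a vertex $c$, and sum over $c$. Cut $A_1$ into three trees at the vertex $x'$ where its path to $c$ leaves its backbone. This bounds the sum over $A_1\ni x,u,c$ by

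$$\sum_{x'}\tau_{z,\zeta}(x,x')\,\tau_{z,\zeta}(x',u)\,\tau_z(x',c).\tag{3.3}$$

The same bound applies to $A_2$. The subtracted terms are therefore at most

$$z\,\tau_{z,\zeta}\big[\tau_z^2\circ(\tau_{z,\zeta}D\tau_{z,\zeta})\big]\tau_{z,\zeta}.$$

Dividing by $zg^2$ gives (3.1).

For the self-avoiding walk, we mark a bond in the same way. If the two resulting walks meet at $c$, we cut both at $c$. This gives (3.1) with $H_t=I\circ(G_tDG_t)$.

For percolation, the cluster size has an exponential tail below $t_c$ [2], which justifies differentiation and Russo's formula (see [10]). The upper bound follows from the BK inequality. Counting only closed pivotal bonds, and conditioning on the cluster $\mathcal C(x)$, gives

$$G_t'(x,y)\ge\sum_{u,v}D(u,v)\,\mathbb E\big[\mathbf 1[u\in\mathcal C(x)]\,G_t^{\mathcal C(x)}(v,y)\big].$$

Here $G_t^U(v,y)$ is the probability of a connection avoiding the set $U$. By the BK inequality,

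$$G_t^U(v,y)\ge G_t(v,y)-\sum_{c\in U}G_t(v,c)G_t(c,y),$$

$$\mathbb P(u,c\in\mathcal C(x))\le\sum_{x'}G_t(x,x')G_t(x',u)G_t(x',c).$$

These give (3.1), since $G_t\le G_s$.

For the Ising model in finite volume,

$$G_t'(x,y)=(G_tDG_t)(x,y)+\tfrac12\sum_{u,v}D(u,v)U_4(x,y,u,v),$$

where $U_4$ is the fourth Ursell function. The Lebowitz inequality [18] and the tree diagram bound [1] state that

$$0\le-U_4(x,y,u,v)\le2\sum_cG_t(x,c)G_t(y,c)G_t(u,c)G_t(v,c).$$

The integrated identity passes to infinite volume by dominated convergence. Below $t_c$ the Gibbs state is unique, so the correlations are continuous in $t$. This gives continuous differentiability and (3.1). □

For the three models other than lattice trees, the upper bound in (3.1) also holds in finite subgraphs. As in [2], this implies that $\chi_t\ge(t_c-t)^{-1}$, so $\chi_t\to\infty$ as $t\uparrow t_c$.

## 4 Comparison with the mean-field model

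Throughout this section, we fix $a\in\{0,1,2\}$ and assume (2.1) with $d>2a+4$. By decreasing $d$, we may assume that $d\le9$. Choose $\theta\in(0,\frac1{36}]$ so small that

$$\alpha:=(1-\theta)d/2>a+2+3\theta,\tag{4.1}$$

and set

$$\varepsilon=\theta/12,\qquad C_1=4\kappa(4/\theta)^{d/2},\qquad C_0=6C_1.$$

The case $n=1$ of (2.1) gives $\kappa\ge\frac12$, so $C_0\ge1$. Constants $C$ depend only on $a$, $d$, $\kappa$ and $\theta$. For an admissible family, let

$$P_t=G_t/\chi_t,\qquad S_t=\operatorname{tr}P_t^6.$$

**Proposition 4.1** *There is a function $\omega=\omega(\Delta)$, depending only on $a,d,\kappa,\theta$ and tending to $0$ as $\Delta\to\infty$, with the following property. Suppose that $\omega\le\theta/192$, and that an admissible family of type $(a,b)$ with $b\le e^8$ obeys*

$$\|H_s\|_1\le\varepsilon,\qquad\chi_t^\alpha S_t\le2C_0\quad(0\le t\le s).\tag{4.2}$$

*Then*

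$$\|H_s\|_1\le\omega,\qquad\chi_t^\alpha S_t\le C_0\quad(0\le t\le s),\qquad\operatorname{tr}G_s^{a+2}\le1+\omega.\tag{4.3}$$

The hypotheses of the proposition are in force for the rest of the section. We often omit the subscript $t$.

### 4.1 Traces and Laplacians

The bounded $\Gamma$-invariant operators on $\ell^2(V)$ form a von Neumann algebra. By unimodularity, $\operatorname{tr}$ is a faithful normal trace on it, with $\operatorname{tr}I=1$ (see [17, Section 5]). We write $\preceq$ for the order of quadratic forms. We will use two standard facts about such traces [9]. First, for self-adjoint $Y$ and $Z$,

$$Y\preceq Z\quad\Longrightarrow\quad\operatorname{tr}\mathbf 1[Y>\lambda]\le\operatorname{tr}\mathbf 1[Z>\lambda]\qquad(\lambda\in\mathbb R).\tag{4.4}$$

Second, Hölder's inequality holds for the norms $(\operatorname{tr}|K|^q)^{1/q}$.

The polar decomposition $K=U|K|$ and the Cauchy–Schwarz inequality give

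$$|K(x,y)|=\big|\langle|K|^{1/2}U^*\delta_x,|K|^{1/2}\delta_y\rangle\big|\le\operatorname{tr}|K|.$$

Hence, if $K$ is a product of six factors $P$ and any number of factors $D$, in any order, then

$$\|K\|_\infty\le\operatorname{tr}P^6=S.\tag{4.5}$$

The *Laplacian* of a symmetric nonnegative kernel is $\mathcal L(K)=\|K\|_1I-K$. Its quadratic form is $\frac12\sum_{x,y}K(x,y)(\varphi(x)-\varphi(y))^2$. Thus $\mathcal L$ is additive, $0\preceq\mathcal L(K)\preceq2\|K\|_1I$, and

$$K\le K'\quad\Longrightarrow\quad\mathcal L(K)\preceq\mathcal L(K').\tag{4.6}$$

It is (4.6) that converts entrywise inequalities into operator inequalities. If $K_1,\dots,K_n$ are symmetric and stochastic, and $K=K_1\cdots K_n$, then the Cauchy–Schwarz inequality along an $n$-step path gives

$$\mathcal L\big(\tfrac12(K+K^*)\big)\preceq n\sum_{i=1}^n\mathcal L(K_i).\tag{4.7}$$

Let $L=\mathcal L(D)=I-D$, whose spectrum lies in $[0,2]$. Then

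$$N(\lambda):=\operatorname{tr}\mathbf 1[L\le\lambda]\le4\kappa\lambda^{d/2}\qquad(\lambda>0).\tag{4.8}$$

For $\lambda\le1$, this follows from (2.1) with $n=\lceil1/\lambda\rceil$, since $(1-\lambda/2)^n\ge\frac14$. For $\lambda>1$ it is trivial.

### 4.2 The Riccati inequalities

Let $\ell_t=\mathcal L(P_t)=I-P_t$, and define

$$\Psi(Y)=Y-Y^2+(I-Y)L(I-Y).$$

Let $E=GDG-G'$ and $\rho=\|E\|_1/\chi^2$. By (3.1) and (4.2), we have $0\le E\le GHG$, $0\le\rho\le\varepsilon$ and $\chi'=(1-\rho)\chi^2$.

We differentiate $\mathcal L(G)=\chi\ell$, and use

$$\mathcal L(GDG)=\chi^2(I-PDP)=\chi^2(2\ell-\ell^2+PLP).$$

This gives

$$\chi^{-1}\ell'=\Psi(\ell)+\rho\ell-\chi^{-2}\mathcal L(E).$$

By (4.6) and (4.7),

$$0\preceq\mathcal L(E)\preceq\mathcal L(GHG)\preceq\chi^2\big(6\varepsilon\ell+3\mathcal L(H)\big).$$

Therefore

$$\Psi(\ell)-6\varepsilon\ell-3\mathcal L(H)\;\preceq\;\chi^{-1}\ell'\;\preceq\;\Psi(\ell)+\varepsilon\ell.\tag{4.9}$$

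The next lemma is the usual comparison principle for Riccati equations. It does not require the operators to commute.

**Lemma 4.2** *Let $Y_t,Z_t$ be continuously differentiable families of bounded self-adjoint operators, with $Y_0=Z_0=0$, and let $c\in\mathbb R$. If*

$$\chi^{-1}Y'-\Psi(Y)-cY\preceq\chi^{-1}Z'-\Psi(Z)-cZ$$

*on $[0,s]$, then $Y\preceq Z$ on $[0,s]$.*

**Proof.** We have $\Psi(Y)=Y+L-YL-LY-YDY$. Hence $M=Z-Y$ obeys $M'\succeq MF+F^*M$, where

$$F=\chi\big[\tfrac12(1+c)I-L-\tfrac12D(Y+Z)\big].$$

Let $U$ be the invertible solution of $U'=-FU$, $U_0=I$. Then $(U^*MU)'\succeq0$, so $M\succeq0$. □

Let $h(u)=u/(1+u)$. In the mean-field model, $\ell=h(yL)$ with $y=\chi-1$, and $\chi^{-1}\ell'=\Psi(\ell)$. We will compare $\ell$ with the operators $(1\pm\theta)h(yL)$, for slightly different choices of $y$. These are functions of $L$, so it suffices to calculate at a point $\lambda\in[0,2]$ of its spectrum.

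Write $f=h(y\lambda)$, $m=(1+c)f$ and $\psi(m)=m-m^2+(1-m)^2\lambda$. Then

$$m'=(1+c)y'\lambda(1-f)^2,\qquad y\lambda(1-f)=f,\tag{4.10}$$

$$\psi(m)=(1+c)^2f(1-f)-cm+(1-m)^2\lambda.\tag{4.11}$$

**Lemma 4.3** *For $0\le t\le s$, we have $\ell\preceq(1+\theta)I$ and $\ell\preceq2\chi^{1+2\theta}L$.*

**Proof.** Take $c=\theta$ and $y=\chi^{1+2\theta}-1$. Then

$$\chi^{-1}y'=(1+2\theta)(1-\rho)(y+1)\ge(1+\theta)y+1.$$

By (4.10),

$$\chi^{-1}m'\ge(1+\theta)^2f(1-f)+\lambda(1-f)^2.$$

Since $(1-m)^2\le(1-f)^2+\theta^2f^2$, it follows from (4.11) that

$$\chi^{-1}m'-\psi(m)\ge\theta m-2\theta^2f^2\ge\varepsilon m.$$

By (4.9) and Lemma 4.2, $\ell\preceq(1+\theta)h(yL)$. This implies both bounds. □

### 4.3 The error term

To use the left inequality in (4.9), we need a bound on $\mathcal L(H)$. We obtain it by decomposing the two-point function into scales. Let

$$\sigma(x)=\min\{\Delta^{-1},x^{-\alpha}\}\qquad(x\ge1).$$

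**Lemma 4.4** *Let $W_t$ be either $G_t^n$ with $1\le n\le4$, or $G_tDG_t$, in which case we set $n=2$. Then*

$$W_t\le I\circ W_0+C\int_1^{\chi_t+1}x^{n-1}K_x\,dx,\tag{4.12}$$

*where the $K_x$ are symmetric stochastic kernels with*

$$\|K_x\|_\infty\le C\sigma(x),\qquad\mathcal L(K_x)\preceq Cx^{1+2\theta}L.\tag{4.13}$$

**Proof.** A *word of order $n$* is a product of $n$ factors $G$, with at most one factor $D$ between consecutive ones. By (3.1), its derivative is at most the sum of the $n$ words of order $n+1$ obtained by replacing one $G$ by $GDG$. At time 0, a word equals a power of $D$.

By (3.2) and (4.2), $\chi'\ge\chi^2/2$. Hence $t-u\le2/\chi_u$ for $0\le u\le t$, and in particular $t\le2$. Integrating the inequality for words $6-n$ times gives

$$W_t\le I\circ W_0+C\sum_{i=1}^4D^i+C\int_0^t(t-u)^{5-n}\chi_u^6\,M_u\,du.\tag{4.14}$$

Here $M_u$ is an average of products of six factors $P_u$ and between one and five factors $D$. Since $W_t$ is symmetric, we may replace $M_u$ by its symmetrisation.

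A product of doubly stochastic kernels that includes a factor $D$ has entries at most $\Delta^{-1}$. With (4.5) and (4.2), this gives

$$\|M_u\|_\infty\le\min\{\Delta^{-1},2C_0\chi_u^{-\alpha}\}.$$

By (4.7) and Lemma 4.3, $\mathcal L(M_u)\preceq C\chi_u^{1+2\theta}L$.

In the integral in (4.14), we use $t-u\le2/\chi_u$ and $du\le2\chi_u^{-2}d\chi_u$. We then set $x=\chi_u+1$ and $K_x=M_u$, which defines $K_x$ for $x\ge2$. For $1\le x<2$, we take $K_x=\frac14\sum_{i=1}^4D^i$, which also obeys (4.13). □

For a sufficiently large constant $C$, define

$$\omega=C\int_1^\infty x^{a+1+3\theta}\sigma(x)\,dx.\tag{4.15}$$

By (4.1) and dominated convergence, $\omega\to0$ as $\Delta\to\infty$. This is where the condition $d>2a+4$ is needed.

**Lemma 4.5** *We have $\operatorname{tr}G_s^{a+2}\le1+\omega$ and, for $0\le t\le s$,*

$$\|H_t\|_1\le\omega,\qquad\mathcal L(H_t)\preceq\omega\chi_t^{1-\theta}L.$$

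**Proof.** The first bound is the diagonal entry of (4.12), with $n=a+2$.

For $H_t$, we apply Lemma 4.4 to $G_tDG_t$, with kernels $\tilde K_y$. If $a\ge1$, we also apply it to $G_s^a$, with kernels $K_x$. In the product $K_x\circ\tilde K_y$, we bound the factor of larger scale by its supremum. This gives

$$H_t\le C\Big(\int_1^\infty y\,\sigma(y)\,dy\Big)I+C\int_1^{\chi_s+1}\!\!dx\int_1^{\chi_t+1}\!\!dy\;x^{a-1}y\,\sigma(x\vee y)\,K_{x,y},\tag{4.16}$$

where $K_{x,y}$ is $K_x$ if $x\le y$, and $\tilde K_y$ otherwise. The double integral is absent when $a=0$.

Integration over the smaller of the two variables gives

$$\|H_t\|_1\le C\int_1^\infty x^{a+1}\sigma(x)\,dx.$$

The first term of (4.16) has zero Laplacian. In the second, $x\wedge y\le2\chi_t$, so by (4.13),

$$\mathcal L(K_{x,y})\preceq C(x\wedge y)^{1+2\theta}L\preceq C\chi_t^{1-\theta}(x\vee y)^{3\theta}L.$$

The last bound of the lemma follows from (4.6), after the same integration. □

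### 4.4 Decay of the trace

The next lemma takes the place of an infrared bound.

**Lemma 4.6** *For $0\le t\le s$, and with $y=\frac12(\chi^{1-\theta}-1)$,*

$$P\preceq\theta I+(1-\theta)(I+yL)^{-1}.\tag{4.17}$$

**Proof.** Let $Y=\mathcal L(H)/(2\omega)$. By Lemma 4.5, $0\preceq Y\preceq I$ and $Y\preceq\chi^{1-\theta}L$. The function $h$ is operator monotone, because inversion reverses order. Thus $Y\preceq2h(Y)\preceq2h(\chi^{1-\theta}L)$. Since $\omega\le\theta/192$, we obtain

$$3\mathcal L(H)\preceq\tfrac{\theta}{16}\,h(\chi^{1-\theta}L).\tag{4.18}$$

Now take $c=-\theta$ in (4.10)–(4.11). Since $\chi^{-1}y'\le(1-\theta)y+\frac12$,

$$\chi^{-1}m'\le(1-\theta)^2f(1-f)+\tfrac12\lambda(1-f)^2.$$

Also, $1-m\ge1-f\ge0$ and $6\varepsilon=\theta/2$. Therefore

$$\psi(m)-6\varepsilon m-\chi^{-1}m'\ge\tfrac14\theta f+\tfrac12\lambda(1-f)^2.$$

If $y\lambda\ge1$, the right side is at least $\theta/8$. If $y\lambda<1$, it is at least

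$$\tfrac18(\theta y+1)\lambda\ge\tfrac{\theta}{16}\chi^{1-\theta}\lambda.$$

In both cases it is at least $\frac\theta{16}h(\chi^{1-\theta}\lambda)$.

By (4.18), the operator $Z=(1-\theta)h(yL)$ therefore obeys

$$\chi^{-1}Z'\preceq\Psi(Z)-6\varepsilon Z-3\mathcal L(H).$$

By (4.9) and Lemma 4.2, $Z\preceq\ell$, which is (4.17). □

**Proof of Proposition 4.1.** In view of Lemma 4.5, only the bound on $S_t$ remains. By (4.17), (4.4) and (4.8),

$$\operatorname{tr}\mathbf 1[P>2\theta]\le\min\{1,N(1/(\theta y))\}\le C_1\chi^{-\alpha}.$$

In the last step, we used $y\ge\chi^{1-\theta}/4$ when $\chi^{1-\theta}\ge2$, and the bound 1 otherwise. By Lemma 4.3, the spectrum of $P$ lies in $[-\theta,1]$. Hence

$$\operatorname{tr}(P^7D)\le\operatorname{tr}|P|^7\le2\theta S+C_1\chi^{-\alpha}.\tag{4.19}$$

We now return to entrywise inequalities. By (3.1) and (3.2),

$$P'\le\chi\big(PDP-(1-\varepsilon)P\big).$$

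The entries of $P^5$ are nonnegative, so

$$S'=6\operatorname{tr}(P^5P')\le6\chi\big(\operatorname{tr}(P^7D)-(1-\varepsilon)S\big).$$

We insert (4.19), and use $\chi'\le\chi^2$ and $6(1-3\theta)\ge\frac{11}2\ge\alpha+1$. This gives

$$(\chi^\alpha S)'\le\chi\,(C_0-\chi^\alpha S).$$

Since $\chi_0^\alpha S_0=1\le C_0$, it follows that $\chi_t^\alpha S_t\le C_0$ for all $t\le s$. □

## 5 Critical behaviour

In this section, we remove the assumption (4.2) by a continuity argument. We take $\Delta$ large enough that $\omega\le\theta/192$, which implies $\omega\le\varepsilon/2$. For an admissible family, let

$$\Phi=\max\Big\{\frac{\|H_s\|_1}{\varepsilon},\ \max_{0\le t\le s}\frac{\chi_t^\alpha S_t}{2C_0}\Big\}.$$

When $b\le e^8$, Proposition 4.1 shows that $\Phi\le1$ implies $\Phi\le\frac12$.

**Proof of Theorems 2.1 and 2.2.** We take $a=1$ for percolation and $a=0$ for the other two models. The quantity $\Phi$ is a continuous function of $s\in[0,t_c)$. At $s=0$ it is at most $\frac12$, since $H_0=I\circ D=0$. It cannot take values in $(\frac12,1]$, so it is at most $\frac12$ throughout. Thus (4.3) holds for all $s<t_c$.

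Monotone convergence gives $\operatorname{tr}G_{t_c}^{a+2}\le1+\omega$. By (3.2), $1-\omega\le-(1/\chi_t)'\le1$. Integration from $t$ to $t_c$ gives

$$(1-\omega)(t_c-t)\le\chi_t^{-1}\le t_c-t.$$

Both theorems follow, since $\omega\to0$ as $\Delta\to\infty$. □

**Proof of Theorem 2.3.** We take $a=2$, and regard $\Phi$ as a function of $z\in[0,z_c)$. It is continuous, because $\tau_{z,\zeta}$ is jointly continuous in $\|\cdot\|_1$. It is at most $\frac12$ at $z=0$.

To apply Proposition 4.1, we need to bound $b=g^4$. Decomposing a tree at its root gives one half of the Poisson equation in (2.3):

$$g\le(1+zg/\Delta)^\Delta\le e^{zg}=e^s.$$

If $\Phi\le1$, then $s\le2$ by (3.2), and so $b\le e^8$. As before, we conclude that (4.3) holds for all $z<z_c$. In particular, $z_c\le2$ and $g(z_c)\le e^2$. The bound on $\operatorname{tr}\tau_{z_c}^4$ follows by monotone convergence.

Next, we bound the susceptibility from below. We have

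$$(zX)'=\sum_{A\ni o}w(A)|A|^2=\sum_{y,u}\;\sum_{A\ni o,y,u}w(A)\le X^3,\tag{5.1}$$

by (3.3) with $\zeta=1$. The same inequality holds for the polynomial $X_n$ obtained by restricting to $|A|\le n$. Hence, for $0<z<z_c<z'$,

$$(zX_n(z))^{-2}\le(z'X_n(z'))^{-2}+2z^{-3}(z'-z).$$

Letting $n\to\infty$ and then $z'\downarrow z_c$ gives

$$X(z)^2\ge\frac{z}{2(z_c-z)}.\tag{5.2}$$

We can now locate the critical point. By (5.2), $\chi_s=X/g$ diverges as $z\uparrow z_c$. By (3.2),

$$(1-\omega)s\le1-\chi_s^{-1}\le s,$$

so $s_c=z_cg(z_c)$ lies in $[1,(1-\omega)^{-1}]$. Since $ds/dz=X=g\chi_s$,

$$\frac{d\log g}{ds}=\frac{1-\chi_s^{-1}}{s}\in[1-\omega,1].$$

Thus $(1-\omega)s_c\le\log g(z_c)\le s_c$. It follows that $g(z_c)\to e$ and $z_c\to e^{-1}$ as $\Delta\to\infty$. In particular, we may assume that $z_c\ge\frac13$.

It remains to reverse (5.1). Choose a tree $A_1\ni o,y$, a vertex $r$ on its backbone from $o$ to $y$, a neighbour $v$ of $r$, and a tree $A_2\ni v,u$ disjoint from $A_1$. Together with the bond $\{r,v\}$, these form a tree $A\ni o,y,u$. The triple $(A,y,u)$ determines all the choices, since $r$ is the branch point for $o,y,u$. The total weight of the choices is therefore a lower bound on $(zX)'$.

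If the disjointness condition is ignored, then by (3.2) the total weight is at least

$$zX\,\partial_\zeta\|\tau_{z,\zeta}\|_1\big|_{\zeta=1}\ge(1-\omega)z^2X^3.$$

We must subtract the terms in which $A_1$ and $A_2$ share a vertex $c$. Write $\tau=\tau_z$, and let $x$ be the vertex at which the path to $c$ leaves the backbone of $A_1$. According to the order of $x$ and $r$ on the backbone, the sum over $A_1$ is at most

$$\sum_x\big[\tau(o,x)\tau(x,r)\tau(r,y)+\tau(o,r)\tau(r,x)\tau(x,y)\big]\tau(x,c).$$

The sum over $A_2$ is at most $\sum_{x'}\tau(v,x')\tau(x',u)\tau(x',c)$. We multiply these bounds by $zD(r,v)$ and sum over all vertices. Each of the two terms gives $zX^3\operatorname{tr}(\tau^4D)$, and $\operatorname{tr}(\tau^4D)=\|H_s\|_1\le\omega$. Therefore

$$(zX)'\ge z\big[(1-\omega)z-2\omega\big]X^3\ge\tfrac1{20}X^3\qquad(\tfrac14\le z<z_c).$$

Integration up to $z_c$ bounds $(z_c-z)X(z)^2$ above by an absolute constant, for $z\ge\frac14$. With (5.2), this proves $X(z)\asymp(z_c-z)^{-1/2}$ in that range. For $z<\frac14$, the result follows from $1\le X(z)\le X(\frac14)$ and $\frac1{12}\le z_c-z\le2$. □

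## 6 Spread-out graphs

**Proof of Theorem 2.4.** We use a subscript $R$ for quantities defined on $\mathbb G_R$, so that $\mathbb G_1=\mathbb G$. The group $\Gamma$ acts by automorphisms on each $\mathbb G_R$, and $\Delta_R=|B(o,R)|-1\to\infty$.

On a transitive graph with $|B(o,r)|\ge cr^d$, the $n$-step return probability of simple random walk is $O(n^{-d/2})$ [28, Corollary 14.5]. The same then holds for the lazy walk, so $\mathbb G$ obeys (2.1) with some constant $\kappa_1$.

Let $x,y$ be neighbours in $\mathbb G$, and let $u\in B(x,R-1)$. Then $u$ is within distance $R$ of both $x$ and $y$, and

$$(\varphi(x)-\varphi(y))^2\le2(\varphi(x)-\varphi(u))^2+2(\varphi(y)-\varphi(u))^2.$$

We average over $u$, multiply by $D_1(x,y)$, and sum over $x$ and $y$. This gives

$$L_1\preceq\frac{4\Delta_R}{|B(o,R-1)|}\,L_R\preceq4\Delta_1L_R.$$

The second inequality holds because each vertex of $B(o,R)\setminus\{o\}$ has a neighbour in $B(o,R-1)$. By (4.4) and (4.8),

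$$N_R(\lambda)\le N_1(4\Delta_1\lambda)\le4\kappa_1(4\Delta_1\lambda)^{d/2}.$$

Therefore

$$\operatorname{tr}\Big[\Big(\frac{I+D_R}2\Big)^n\Big]\le\operatorname{tr}e^{-nL_R/2}=\frac n2\int_0^\infty e^{-n\lambda/2}N_R(\lambda)\,d\lambda\le\kappa n^{-d/2},$$

with $\kappa$ depending only on $d$, $\kappa_1$ and $\Delta_1$. Theorems 2.1–2.3 now apply to $\mathbb G_R$ for all large $R$. □

## References

[1] M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. *Commun. Math. Phys.* **86** (1982).

[2] M. Aizenman and C.M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* **36** (1984).

[3] D.J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. *Ann. Probab.* **19** (1991).

[4] C. Borgs, J. Chayes, R. van der Hofstad and G. Slade. Mean-field lattice trees. *Ann. Comb.* **3** (1999).

[5] A. Bovier, J. Fröhlich and U. Glaus. Branched polymers and dimensional reduction. In *Critical Phenomena, Random Systems, Gauge Theories*. North-Holland (1986).

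[6] D. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions. *Commun. Math. Phys.* **97** (1985).

[7] H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438 (2026).

[8] H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Commun. Math. Phys.* **343** (2016).

[9] T. Fack and H. Kosaki. Generalized $s$-numbers of $\tau$-measurable operators. *Pacific J. Math.* **123** (1986).

[10] G. Grimmett. *Percolation*, 2nd edition. Springer (1999).

[11] T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. *Commun. Math. Phys.* **128** (1990).

[12] T. Hara and G. Slade. On the upper critical dimension of lattice trees and lattice animals. *J. Stat. Phys.* **59** (1990).

[13] T. Hutchcroft. Self-avoiding walk on nonunimodular transitive graphs. *Ann. Probab.* **47** (2019).

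[14] T. Hutchcroft. Percolation on hyperbolic graphs. *Geom. Funct. Anal.* **29** (2019).

[15] T. Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. *J. Amer. Math. Soc.* **33** (2020).

[16] T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. *J. Stat. Phys.* **189** (2022).

[17] D. Aldous and R. Lyons. Processes on unimodular random networks. *Electron. J. Probab.* **12** (2007).

[18] J.L. Lebowitz. GHS and other inequalities. *Commun. Math. Phys.* **35** (1974).

[19] R. Lyons and Y. Peres. *Probability on Trees and Networks*. Cambridge University Press (2016).

[20] A. Nachmias and Y. Peres. Non-amenable Cayley graphs of high girth have $p_c<p_u$ and mean-field exponents. *Electron. Commun. Probab.* **17** (2012).

[21] M.D. Penrose. On the spread-out limit for bond and continuum percolation. *Ann. Appl. Probab.* **3** (1993).

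[22] M.D. Penrose. Self-avoiding walks and trees in spread-out lattices. *J. Stat. Phys.* **77** (1994).

[23] C. Pittet and L. Saloff-Coste. On the stability of the behavior of random walks on groups. *J. Geom. Anal.* **10** (2000).

[24] A. Sakai. Lace expansion for the Ising model. *Commun. Math. Phys.* **272** (2007).

[25] R.H. Schonmann. Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. *Commun. Math. Phys.* **219** (2001).

[26] P. Spanos and M. Tointon. Spread-out percolation on transitive graphs of polynomial growth. Preprint (2024).

[27] H. Tasaki and T. Hara. Critical behavior in a system of branched polymers. *Prog. Theor. Phys. Suppl.* **92** (1987).

[28] W. Woess. *Random Walks on Infinite Graphs and Groups*. Cambridge University Press (2000).
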